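\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\csing}{c_P^{\operatorname{sing}}}
\newcommand{\cres}{c_P^{\operatorname{res}}}

\title[Quantitative Oppenheim for ternary polynomials]{Quantitative Oppenheim for every irrational\\ ternary quadratic polynomial}
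\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We solve the inhomogeneous quantitative Oppenheim problem in signature
$(2,1)$. The asymptotic formula holds for every irrational polynomial, with
no Diophantine hypothesis. For homogeneous forms it gives a necessary and
sufficient condition for the conclusion of Kim's theorem.
\end{abstract}
\maketitle

\section{Introduction}
Let $Q$ be a nondegenerate indefinite quadratic form in $n\ge3$ variables,
let $\xi\in\R^n$, and put $P(x)=Q(x+\xi)$. The polynomial $P$ is
\emph{rational} if $Q$ is a multiple of a rational form and $\xi\in\Q^n$.
For $\xi=0$, Margulis's solution of the Oppenheim conjecture \cite{Mar}
shows that an irrational $P$ takes a dense set of values on $\Z^n$. The
quantitative problem is to find the growth of
$$
N_P(a,b;T):=\#\{x\in\Z^n:\|x\|<T,\ a<P(x)<b\}.
$$
For $\xi=0$, Dani--Margulis \cite{DM} proved the expected lower bound, and
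Eskin--Margulis--Mozes \cite{EMM98} proved the asymptotic formula outside
the signatures $(2,1)$ and $(2,2)$. In those two signatures the formula
fails for some irrational forms. Under a polynomial Diophantine condition
it was obtained in signature $(2,2)$ in \cite{EMM05}, with a new proof by
Kim--Oh \cite{KO}, and in signature $(2,1)$ by Kim \cite{Kim}.
Lindenstrauss--Mohammadi--Wang--Yang \cite{LMWY} added a power saving to
Kim's theorem.

For general $\xi$, following work of Marklof \cite{Mk} on special forms,
Margulis--Mohammadi \cite{MM} proved the lower bound in all signatures and
the asymptotic formula in the higher ones. In signature $(2,2)$ they
obtained the formula when either $Q$ or $\xi$ is Diophantine. In signature
$(2,1)$ their asymptotic formula requires $Q$ to be rational and $\xi$ to be
Diophantine.

To our knowledge, two problems have thus remained open in three variables.
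One is to prove the analogue of the Margulis--Mohammadi theorem. The other,
open even for $\xi=0$, is to decide exactly when the expected formula holds
and what replaces it when it fails. This paper settles both.

From now on $n=3$ and $\|\cdot\|$ is the Euclidean norm. We identify forms
with their Gram matrices and rescale every form to have determinant $-1$.
Up to an affine change of its values, every real quadratic polynomial on
$\R^3$ with nondegenerate indefinite quadratic part is then one of our $P$.

A line or plane in $\R^3$ is \emph{integral} if it is the affine span of its
integer points. A \emph{null line} of $P$ is an integral line $\ell$ on
which $P$ is constant. We write $P(\ell)$ for this value and $\|\ell\|$ for
the norm of a primitive direction vector. A \emph{null plane} of $P$ is an
integral plane $\Pi$ tangent to the cone $\{P=0\}$. We write $w_\Pi$ for a
primitive normal vector. On $\Pi$ we have $P=c_\Pi t^2$, where $c_\Pi>0$ and
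$t$ is the signed distance to the line of tangency. For irrational $P$, put
$$
\csing(a,b)=\sum_{\ell:\ a<P(\ell)<b}\frac2{\|\ell\|}
+\sum_{\Pi}\frac{2\,|\{t\in\R:a<c_\Pi t^2<b\}|}{\|w_\Pi\|},
$$
where $\Pi$ runs over the null planes containing no null line. Both sums are
finite (Lemma~\ref{lem:sing}). Let $\lambda_Q$ be the measure
$d(\mathrm{area})/\|\nabla Q\|$ on $\{Q=0\}$, and put
$C_Q=\lambda_Q\{\|y\|<1\}$. The volume of the region defining $N_P(a,b;T)$ is
asymptotic to $C_Q(b-a)T$, so the expected formula is
\begin{equation}\label{eq:expected}
N_P(a,b;T)\sim\bigl(C_Q(b-a)+\csing(a,b)\bigr)T .
\end{equation}

\subsection*{Main theorem}
Let $P'(x)=Q'(x+\xi')$ be rational. Let $\hgt(Q')$ be the norm of a
primitive integral matrix proportional to $Q'$, let $\den(\xi')$ be the least
common denominator of the coordinates of $\xi'$, and set
$$
\hgt(P')=\hgt(Q')\den(\xi'),\qquad
\dist(P,P')=\|Q-Q'\|+\|\xi-\xi'\|.
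$$
The null lines of $P'$ with a given value $u$ have a density
$$
\sigma_{P'}(u)=\lim_{Y\to\infty}Y^{-1}\#\{\ell:P'(\ell)=u,\ \|\ell\|\le Y\},
$$
which vanishes outside a discrete set of $u\ge0$. It is computed from
finitely many congruence classes in Lemma~\ref{lem:lines}.

For large $T$, let $P_T$ be a rational polynomial nearest to $P$ among those
of height at most $T^{1/3}$. With $P'=P_T$, define
$$
\cres(a,b;T)=\frac2{C_{Q'}}\sum_u\sigma_{P'}(u)\,
\lambda_{Q'}\{y:\|y\|<1,\ a<u+P(Ty-\xi')<b\}.
$$

\begin{theorem}\label{thm:main}
For every irrational $P$ and every $a<b$, as $T\to\infty$,
$$
N_P(a,b;T)=\bigl(C_Q(b-a)+\csing(a,b)\bigr)T+\cres(a,b;T)\,T\log T+o(T).
$$
\end{theorem}

The logarithmic term is visible only if $P$ has exponentially good rational
approximations.

\begin{cor}\label{cor:dio}
Let $P$ be irrational, and suppose that
$$
\dist(P,P')\ge\exp\bigl(-\hgt(P')^{1/50}\bigr)
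$$
for all but finitely many rational $P'$. Then \eqref{eq:expected} holds for
every $a<b$.
\end{cor}

The hypothesis holds if, for some $M$, either
$\|Q-Q'\|\gg\hgt(Q')^{-M}$ for all rational $P'$, or
$\|\xi-\xi'\|\gg\den(\xi')^{-M}$ for all $\xi'\in\Q^3$. This is the
Margulis--Mohammadi theorem in signature $(2,1)$. By Liouville's inequality
it covers every irrational $P$ with algebraic coefficients. The corollary
also covers, with any $\xi$, many forms excluded in \cite{Kim}, such as
$x_1^2+x_2^2-\alpha x_3^2$ with $\alpha=\sum10^{-j!}$.

\begin{cor}\label{cor:all}
For every irrational $P$ and every $a<b$,
$$
\liminf_{T\to\infty}\frac{N_P(a,b;T)}T=C_Q(b-a)+\csing(a,b),
\qquad N_P(a,b;T)=o(T\log T).
$$
\end{cor}

\subsection*{The sharp Diophantine condition}
If $P'$ is rational, the line of tangency of a null plane $\Pi$ has a
primitive integral direction $v_\Pi$. Put
$$
\varrho(P')=\limsup_{Y\to\infty}Y^{-1}
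\#\{\Pi:\min(\|v_\Pi\|,\|w_\Pi\|)\le Y\}.
$$
For $\xi'=0$, this is comparable to the density of rational points on the
conic $Q'=0$ plus the density on the dual conic.

\begin{theorem}\label{thm:sharp}
Let $P$ be irrational. Suppose that $\xi=0$ (respectively, that $Q$ is a
multiple of a rational form). Then \eqref{eq:expected} holds for all $a<b$
if and only if
$$
\varrho(P')\log\frac1{\dist(P,P')}\longrightarrow0
$$
as $P'\to P$ through rational polynomials with $\xi'=0$ (respectively, with
$Q'=Q$).
\end{theorem}

\begin{cor}\label{cor:cf}
Let $\beta$ be irrational, with continued fraction denominators $q_j$. The
polynomial $(x_2+\beta)^2-x_1x_3$, rescaled as above, satisfies
\eqref{eq:expected} for all $a<b$ if and only if
$$
\frac{\log q_{j+1}}{q_j}\prod_{p\mid q_j}\frac{2p}{p+1}\longrightarrow0 .
$$
\end{cor}

Our strategy comes from Kim--Oh \cite{KO}, which builds on \cite{Kim}. One
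omits the nearly null rational objects, and controls the others by showing
that an exceptional set is rarely visited. In particular we use the
avoidance argument of \cite[Section~7]{KO}: quantitative nondivergence is
applied in an auxiliary representation, after a dilation commuting with the
orthogonal group, and its obstruction is read as a rational approximation.
There the obstruction contradicts the Diophantine hypothesis. Here it can
occur, and we identify and count the points responsible for it. We also
replace the Margulis inequality and its iteration by a single weak-type
estimate at the critical exponent.

Growth of order $T\log T$ on rational quadrics is well known; see \cite{OS}.
It is the source of the counterexamples in \cite{EMM98}.
Theorem~\ref{thm:main} says that it is the only way in which
\eqref{eq:expected} can fail. The proof uses Ratner's theorem and gives no
rate for the term $o(T)$.

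\subsection*{Organization of the paper}
Section~2 fixes notation and explains the argument. Sections~3 and~4 are
arithmetic: they count the points to be omitted. Section~5 proves the
weak-type estimate and Section~6 the avoidance estimate. Section~7 combines
them to find the limit of the modified Siegel transform. Section~8 deduces
the results stated above.

\section{Notation and proof ideas}

\subsection*{Notation}
Fix an irrational $P$. Rational polynomials $P'$ are always taken in a small
fixed neighborhood of $P$. Implied constants may depend on $P,a,b$ and on
parameters declared fixed, but not on $P'$ or $T$. We write $|\cdot|$ for
Lebesgue measure on $\R$, and $B,B'$ for the bilinear forms of $Q,Q'$. Let
$\mu>0$ be such that $\mu Q'$ is a primitive integral matrix. Then
$\mu\asymp\hgt(Q')$, and $\mu^2Q'^{-1}=-\operatorname{adj}(\mu Q')$ is
integral. Hence $\hgt(Q'^{-1})\ll\hgt(Q')^2$, and likewise
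$\hgt(Q')\ll\hgt(Q'^{-1})^2$.

Let $Q_0(z)=z_2^2-2z_1z_3$, with bilinear form $B_0$, so that
$|B_0(z,z')|\le\|z\|\|z'\|$. The group $H=\SO(Q_0)^\circ$ contains
$$
a_T=\begin{pmatrix}T&&\\&1&\\&&T^{-1}\end{pmatrix},\qquad
u_r=\begin{pmatrix}1&r&r^2/2\\&1&r\\&&1\end{pmatrix},
$$
and $a_Tu_r=u_{Tr}a_T$. Put $I=[-2,2]$. Fix any $g\in\SL_3(\R)$ with
$Q=Q_0\circ g$, and set $\iota(x)=g(x+\xi)$ and $g^\vee=gQ^{-1}$. Then
$$
P=Q_0\circ\iota,\qquad Q_0(g^\vee w)=Q^{-1}(w),\qquad
B_0(g^\vee w,gv)=w\cdot v .
$$
For $h\in H$ and primitive $w\in\Z^3$, the planar lattice
$hg\{v\in\Z^3:w\cdot v=0\}$ has covolume $\|hg^\vee w\|$.

For a unimodular lattice $\Delta<\R^3$, let $\alpha(\Delta)\ge1$ be the
largest reciprocal covolume of a nonzero subgroup of $\Delta$. We use the
subcritical moment bound of \cite[Theorem~3.2]{EMM98}, in the form recalled in
\cite[Section~1]{Kim}: for fixed $\Delta$,
\begin{equation}\label{eq:moment}
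\sup_{S\ge1}\int_{-3}^3\alpha(a_Su_r\Delta)^{3/4}\,dr<\infty .
\end{equation}
We also use the standard \emph{sublevel estimate}. If $\pi\ne0$ is a
polynomial of degree at most $d$ with coefficient norm $\|\pi\|$, then in a
fixed bounded interval the set $\{|\pi|\le\theta\|\pi\|\}$ consists of $O(1)$
intervals of length $O(\theta^{1/d})$.

\subsection*{Proof ideas}
Counting reduces to averaging over $r\in I$ the number of points of
$a_Tu_r\iota(\Z^3)$ in a fixed ball. Equidistribution handles bounded
truncations of this number. If the ball contains about $1/\delta$ points,
they lie on a line or plane of covolume about $\delta$. This happens on a set
of $r$ of measure $O(\delta)$. Each of the $\log T$ dyadic values of $\delta$
could therefore contribute as much as the main term.

To gain more, we look at the earlier scale $S=\delta T$. The bad set has
measure $O(\delta)$ times a power of the measure of its $1/S$-neighborhood.
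On that neighborhood, an auxiliary lattice has a bounded vector whose
$H$-invariant component is very small. The avoidance argument then gives a
power saving, unless $P$ is very close to a rational polynomial of small
height. That polynomial must be $P_T$, and integrality forces the points onto
its null lines. We omit these lines and count their points directly by
parametrizing a conic.

\section{Null lines and null planes}
We first count the points on the null lines and planes of $P$. We then turn
to rational polynomials, which may have infinitely many null planes.

For $x\in\Z^3$ and primitive $v\in\Z^3$, the line $\ell=x+\R v$ is null
exactly when $Q(v)=B(v,x+\xi)=0$. An integral plane through $x$ with normal
$w$ is null exactly when $Q^{-1}(w)=w\cdot(x+\xi)=0$. On any tangent plane to
the cone, $P$ is comparable to the squared distance to the line of tangency.
Thus
\begin{equation}\label{eq:linedist}
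P(\ell)\asymp\dist(-\xi,\ell)^2 .
\end{equation}
These statements also hold for $P'$, uniformly. Let $\mathcal S$ be the set of
integer points on null lines or null planes of $P$.

\begin{lem}[The singular count]\label{lem:sing}
The polynomial $P$ has at most four null planes, and finitely many null lines
with value in any bounded interval. Moreover,
$$
\#\{x\in\mathcal S:\|x\|<T,\ a<P(x)<b\}=\csing(a,b)T+o(T).
$$
\end{lem}

\begin{proof}
A nondegenerate conic with five rational points is defined over $\Q$. So if
$Q$ is not a multiple of a rational form, there are at most four directions
$v$ and four normals $w$. If it is, then three directions, or three normals,
give three independent rational linear equations for $\xi$, making $P$
rational. A null plane is determined by its normal. The integral lines in a
given direction form a discrete family, so \eqref{eq:linedist} gives the
finiteness of the lines.

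A null line has $2T/\|\ell\|+O(1)$ integer points in the ball. If a null plane
has rational direction of tangency, all its integer points lie on null lines.
Otherwise it contains no null line, and $a<P<b$ defines at most two strips in
an irrational direction. By Weyl's equidistribution theorem, the number of
points in these strips is their area in the ball divided by $\|w_\Pi\|$, up
to $o(T)$. Two null planes meet in a line on which $P$ is not constant. Hence
the overlaps between the terms of $\csing$ contain $O(1)$ of the points.
\end{proof}

Let $\Sigma$ be the curve of unit vectors on one nappe of $\{Q'=0\}$. There
is a probability measure $\nu$ on $\Sigma$, comparable to arc length, such
that $C_{Q'}^{-1}\lambda_{Q'}$ is the image of $\frac12dt\otimes\nu$ under
$(t,\omega)\mapsto t\omega$, $t\in\R$. A null line $\ell$ of $P'$ has a
direction $\omega_\ell\in\Sigma$. We write
$\sigma_{P'}(J)=\sum_{u\in J}\sigma_{P'}(u)$.

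\begin{lem}[Null lines of a rational polynomial]\label{lem:lines}
There is an absolute constant $C_0\ge1$ such that, for every $u$, every arc
$\mathcal I\subset\Sigma$ and every $Y\ge1$,
\begin{equation}\label{eq:lines}
\#\{\ell:P'(\ell)=u,\ \omega_\ell\in\mathcal I,\ \|\ell\|\le Y\}
=\sigma_{P'}(u)\nu(\mathcal I)Y+O(\hgt(P')^{C_0}Y^{2/3}).
\end{equation}
For every interval $J$,
\begin{equation}\label{eq:sigma-upper}
\sigma_{P'}(J)\ll\varrho(P')(1+|J|)^{1/2}.
\end{equation}
There is $b_0=b_0(P)$ such that, if $\xi'=0$ or $Q'=Q$, then
\begin{equation}\label{eq:sigma-lower}
\sigma_{P'}([0,b_0])\gg\varrho(P').
\end{equation}
\end{lem}

\begin{proof}
We may assume that $Q'$ has a nontrivial rational zero. By \cite{Ca} it has an
integral one of norm $O(\hgt(Q'))$. Complete it to a hyperbolic pair, take
the orthogonal complement, rescale and clear denominators. This gives a
nonsingular integral matrix $M$ of norm $\ll\hgt(Q')^{O(1)}$ such that
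$Q'(Mz)$ is proportional to $z_2^2-z_1z_3$. Put
$\varphi(s,t)=M(s^2,st,t^2)^{\intercal}$. Coprime pairs $\pm(s,t)$ correspond
bijectively to the rational null directions. The primitive vector in such a
direction is $v=\varphi(s,t)/e$, where $e\mid\det M$.

Let $N=\den(\xi')|\det M|$. If $\gamma\in\SL_2(\Z)$ is the identity modulo
$N$, then $\tilde\gamma=M\Sym^2(\gamma)M^{-1}$ lies in $\SL_3(\Z)$, preserves
$Q'$, and is the identity modulo $\den(\xi')$. So
$x\mapsto\tilde\gamma(x+\xi')-\xi'$ preserves both $\Z^3$ and $P'$. Any two
coprime pairs congruent modulo $N$ are related by such a $\gamma$
\cite[Lemma~3.8.2]{DS}. Consequently the class $\mathfrak c$ of $\pm(s,t)$
modulo $N$ determines $e$, the number $s_{\mathfrak c}=\mu/\gcd(\mu Q'v)$, and
the number $m_{\mathfrak c}(u)\le2$ of null lines with direction $v$ and value
$u$.

The image of Lebesgue measure under $\varphi$ is $\SO(Q')^\circ$-invariant,
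so it is a multiple of $\lambda_{Q'}$ on one nappe. The region where
$\|\varphi\|\le eY$ and $\pm\varphi/\|\varphi\|\in\mathcal I$ therefore has area
proportional to $\nu(\mathcal I)Y$. It is semialgebraic of bounded complexity
and lies in a disc of radius $X\ll\hgt(Q')^{O(1)}Y^{1/2}$. By the Lipschitz
principle \cite{Da} and M\"obius inversion, it contains
$\kappa_{\mathfrak c}\nu(\mathcal I)Y+O(X\log 2X)$ directions of class
$\mathfrak c$, for some constant $\kappa_{\mathfrak c}$. Summing over at most
$N^2$ classes gives \eqref{eq:lines}, with
$$
\sigma_{P'}(u)=\sum_{\mathfrak c}\kappa_{\mathfrak c}m_{\mathfrak c}(u).
$$

Now keep only the classes that carry null lines. The null lines with direction
$v$ lie in one null plane, whose normal is $w=\mu Q'v/\gcd(\mu Q'v)$. They are
equally spaced, at distance $\|w\|/\|v\|\asymp s_{\mathfrak c}$. Hence
$$
\varrho(P')\asymp\sum_{\mathfrak c}\kappa_{\mathfrak c}(1+s_{\mathfrak c}^{-1}).
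$$
Since $P'=c_\Pi t^2$ on the plane, with $c_\Pi\asymp1$, there are
$O(1+|J|^{1/2}s_{\mathfrak c}^{-1})$ of these lines with value in $J$. This
proves \eqref{eq:sigma-upper}. If $\xi'=0$, one of the lines has $t=0$. If
$Q'=Q$, then $s_{\mathfrak c}\asymp1$. In either case, for a suitable $b_0$,
the number of lines with value at most $b_0$ is $\gg1+s_{\mathfrak c}^{-1}$.
This proves \eqref{eq:sigma-lower}.
\end{proof}

The next proof reconstructs a form from five null objects, as in \cite{Kim}
and \cite[Section~4]{KO}. Taking them on a short arc, as in the determinant
method \cite{BP}, turns the reconstruction into a density bound.

\begin{lem}[Decay of the density]\label{lem:decay}
One has $\varrho(P')\ll\hgt(P')^{-1/43}$.
\end{lem}

\begin{proof}
Write $\mathsf h=\hgt(Q')$ and $\mathsf m=\den(\xi')$. Suppose that five
integral zeros $v_i$ of $Q'$, of norm at most $Y$, have distinct directions in
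an arc of length $\theta$. The tensors $v_i\otimes v_i\in\Sym^2\R^3$ are
linearly independent. Their wedge product is a nonzero integral quadratic form
proportional to $Q'$, so its norm is $\gg\mathsf h$. Taking divided differences
along $\Sigma$ shows that its norm is $O(Y^{10}\theta^{10})$. Thus
$\theta\gg\mathsf h^{1/10}/Y$, and there are $O(1+Y\mathsf h^{-1/10})$ null planes
with $\|v_\Pi\|\le Y$. Applied to $Q'^{-1}$, the argument gives
$O(1+Y\mathsf h^{-1/20})$ null planes with $\|w_\Pi\|\le Y$.

The normals of null planes lie in $\{w\in\Z^3:w\cdot\xi'\in\Z\}$, a sublattice
of index $\mathsf m$. The normals of three distinct null planes therefore have
determinant at least $\mathsf m$ in absolute value. If they have norm at most
$Y$ and directions in an arc of length $\theta$, this determinant is
$O(Y^3\theta^3)$. So there are $O(1+Y\mathsf m^{-1/3})$ null planes with
$\|w_\Pi\|\le Y$. As $\|w_\Pi\|\ll\mathsf h\|v_\Pi\|$, we obtain
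$$
\varrho(P')\ll\min(\mathsf h^{-1/10},\mathsf h\mathsf m^{-1/3})
+\min(\mathsf h^{-1/20},\mathsf m^{-1/3}).
$$
Bound the two minima by geometric means with weights $(\frac{40}{43},\frac3{43})$
and $(\frac{20}{23},\frac3{23})$, respectively.
\end{proof}

\section{The best approximation and the resonant lines}
We now specify the points to be omitted at scale $T$ and count them. The
quality of a rational approximation at this scale is measured by
$$
W_T(P')=T^2\|Q-Q'\|+T\|\xi-\xi'\|,\qquad
Z_T(P')=\hgt(P')\bigl(1+W_T(P')\bigr).
$$
Rational polynomials are dense, so $P_T\to P$. As $P$ is irrational,
$\hgt(P_T)\to\infty$.

\begin{lem}[Uniqueness of a good approximation]\label{lem:unique}
If $T$ is large and $Z_T(P')\le T^{1/4}$, then $P'=P_T$.
\end{lem}

\begin{proof}
Both $P'$ and $P_T$ are within $T^{-3/4}$ of $P$. Two nonproportional integral
vectors have a nonzero integral $2\times2$ minor. Applying this to the Gram
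matrices, and comparing denominators for the shifts, we see that $P'\ne P_T$
would give $\dist(P',P_T)\gg(\hgt(P')\hgt(P_T))^{-1}\ge T^{-7/12}$.
\end{proof}

For the rest of this section, $P'=P_T$, $W=W_T(P')>0$, $Z=Z_T(P')$ and
$\zeta=\xi-\xi'$. The difference $F=P-P'$ satisfies
$F(y-\xi')=(Q-Q')(y)+2B(y,\zeta)+Q(\zeta)$. Hence
\begin{equation}\label{eq:F}
|F(x)|\ll W,\qquad\|\nabla F(x)\|\ll W/T\qquad(\|x\|\ll T).
\end{equation}
For $\omega\in\Sigma$, put
$$
\Psi_\omega(t)=P(tT\omega-\xi')=F(tT\omega-\xi')
=t^2T^2(Q-Q')(\omega)+2tTB(\omega,\zeta)+Q(\zeta).
$$
In this notation,
\begin{equation}\label{eq:cres}
\cres(a,b;T)=\sum_u\sigma_{P'}(u)\int_\Sigma
|\{|t|<1:a<u+\Psi_\omega(t)<b\}|\,d\nu(\omega).
\end{equation}

\begin{lem}[Size of the resonant coefficient]\label{lem:size}
For every interval $J$,
\begin{equation}\label{eq:spread}
\int_\Sigma|\{|t|<1:\Psi_\omega(t)\in J\}|\,d\nu(\omega)\ll(|J|/W)^{1/5}.
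\end{equation}
Moreover,
\begin{equation}\label{eq:size}
\cres(a,b;T)\ll\varrho(P_T)(1+W)^{-1/5}\ll Z^{-1/43}.
\end{equation}
\end{lem}

\begin{proof}
Put $W_\omega=T^2|(Q-Q')(\omega)|+T|B(\omega,\zeta)|$. The only forms vanishing
on $\Sigma$ are the multiples of $Q'$. Since $\det Q=\det Q'$, we have
$\dist(Q,\R Q')\gg\|Q-Q'\|$, and so $\sup_\Sigma|Q-Q'|\gg\|Q-Q'\|$. Also
$\sup_\Sigma|B(\cdot,\zeta)|\gg\|\zeta\|$. In two rational charts on the conic,
both functions are polynomials of degree at most four, up to factors
comparable to one. The sublevel estimate gives
\begin{equation}\label{eq:negmoment}
\int_\Sigma W_\omega^{-1/5}\,d\nu(\omega)\ll W^{-1/5}.
\end{equation}
The integrand in \eqref{eq:spread} is
$\ll\min(1,(|J|/W_\omega)^{1/2})\le(|J|/W_\omega)^{1/5}$, so \eqref{eq:spread}
follows.

Let $G(s)=\sigma_{P'}((a-s,b-s))$. Then
$\cres=\int_\Sigma\int_{-1}^1G(\Psi_\omega(t))\,dt\,d\nu$. By
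\eqref{eq:sigma-upper}, $G\ll\varrho(P')$ and
$\int_JG\ll\varrho(P')(1+|J|)^{1/2}$. Suppose that $W_\omega\ge1$. The set of
$t$ with $|\Psi_\omega'(t)|\le W_\omega^{3/4}$ has measure $O(W_\omega^{-1/4})$.
Its complement consists of at most two intervals, on each of which
$\Psi_\omega$ is monotone with image of length $O(W_\omega)$. Changing variables
there, we get
$$
\int_{-1}^1G(\Psi_\omega(t))\,dt\ll\varrho(P')\min(1,W_\omega^{-1/4}),
$$
which is also true for $W_\omega<1$. Now use \eqref{eq:negmoment} and
Lemma~\ref{lem:decay}.
\end{proof}

\begin{defn}[Resonant lines]
Put $A=3C_0+30$ and $\eta=1/(2A)$. A line is \emph{resonant} at scale $T$ if
$Z\le T^\eta$ and it is a null line $\ell$ of $P_T$ with
$$
Z^A\le\|\ell\|\le TZ^{-A}.
$$
Let $\mathcal X_T$ consist of $\mathcal S$ and the integer points on resonant
lines.
\end{defn}

By \eqref{eq:F}, a resonant line containing a point with $\|x\|\ll T$ and
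$|P(x)|\ll1$ has value $O(Z)$. The values of $P'$ on $\Z^3$ lie in
$(\mu\den(\xi')^2)^{-1}\Z$, and $\sigma_{P'}(u)\ll1$. Together with
\eqref{eq:linedist} and \eqref{eq:lines}, this shows:
\begin{equation}\label{eq:few}
\parbox{0.84\textwidth}{only $O(Z^3)$ values of size $O(Z)$ occur; the
resonant lines with such values number $O(TZ^{-2})$, and each passes within
$O(Z)$ of the origin.}
\end{equation}

\begin{prop}[The omitted points]\label{prop:omitted}
One has
\begin{multline*}
\#\{x\in\mathcal X_T:\|x\|<T,\ a<P(x)<b\}\\
=\csing(a,b)T+\cres(a,b;T)T\log T+o(T).
\end{multline*}
\end{prop}

\begin{proof}
If $Z>T^\eta$, this follows from Lemma~\ref{lem:sing} and \eqref{eq:size}.
Assume that $Z\le T^\eta$. Only values $u=O(Z)$ matter, both in the count and
in \eqref{eq:cres}.

We first count incidences $(x,\ell)$, where $\ell$ is resonant and
$x\in\ell\cap\Z^3$ satisfies $\|x\|<T$ and $a<P(x)<b$. Let $\ell$ have value $u$
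and direction $\omega$. Write its points as $x=x_\ell+tT\omega$, with
$\|x_\ell\|\ll Z$. Its integer points are spaced by $\|\ell\|/T$ in $t$. For
bounded $t$, \eqref{eq:F} gives
$$
\|x\|/T=|t|+O(Z/T),\qquad P(x)=u+\Psi_\omega(t)+O(WZ/T).
$$
Put $\tau=T^{-1/2}$ and
$$
G_u^\pm(\omega)=|\{|t|<1\pm\tau:\ a\mp\tau W<u+\Psi_\omega(t)<b\pm\tau W\}|.
$$
These sets consist of at most two intervals. So the number of incidences on
$\ell$ lies between the two quantities $TG_u^\pm(\omega)/\|\ell\|+O(1)$.

By \eqref{eq:lines} and partial summation, for any arc $\mathcal I$,
$$
\sum_{\substack{\ell\text{ resonant}\\P'(\ell)=u,\ \omega_\ell\in\mathcal I}}
\frac1{\|\ell\|}=\sigma_{P'}(u)\nu(\mathcal I)\log(TZ^{-2A})+O(Z^{-10}).
$$
For fixed $t$, the inequalities in $G_u^\pm$ cut out $O(1)$ arcs of $\Sigma$,
since they are semialgebraic of bounded complexity. Apply the last formula to
these arcs, integrate in $t$, and sum over $u$ using \eqref{eq:few}. The number
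of incidences lies between the two quantities
$$
T\log(TZ^{-2A})\sum_u\sigma_{P'}(u)\int_\Sigma G_u^\pm\,d\nu+O(TZ^{-2}).
$$
By \eqref{eq:spread}, the sum over $u$ equals $\cres+O(Z^3\tau^{1/5})$. We have
$Z^3\tau^{1/5}\log T\to0$ because $\eta<1/60$. Also $Z\to\infty$, and
$\cres\log Z\to0$ by \eqref{eq:size}. Thus there are $\cres T\log T+o(T)$
incidences.

Next suppose that $x$ lies on two of these lines, with primitive directions
$v,v'$ and $\|v'\|\le\|v\|$. The vector $y=x+\xi'$ is $B'$-orthogonal to $v$ and
$v'$, and $|B'(v,v')|\ge1/\mu$. Decomposing along the hyperbolic plane
$\R v+\R v'$ and its complement gives
$$
B'(z,y)^2=Q'(y)\Bigl(Q'(z)-\frac{2B'(z,v)B'(z,v')}{B'(v,v')}\Bigr)
\qquad(z\in\R^3).
$$
Hence $\|y\|\ll Z\|v\|$. Each line thus has $O(Z)$ integer points in common
with the lines of no greater norm. By \eqref{eq:few}, the number of incidences
exceeds the number of points by $O(T/Z)$.

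Finally, the points of $\mathcal S$ with $a<P<b$ lie in finitely many fixed
planes. A plane contains at most two null directions of $Q'$. It therefore
contains $O(Z^3)$ of our lines, each with $O(TZ^{-A})$ points in the ball, and
it meets each other line at most once. The overlap with $\mathcal S$ is thus
$o(T)$, and Lemma~\ref{lem:sing} completes the proof.
\end{proof}

\section{Local and global weak-type estimates}
We bound the measure of the set on which a translated lattice has a vector of
norm at most $\delta$. The bound is linear in $\delta$, as the critical exponent
requires, but it involves only the square root of the initial height.

\begin{lem}[Local estimate]\label{lem:local}
For every unimodular lattice $\Delta<\R^3$ and $0<\delta\le1$,
$$
|\{r\in[0,1]:\|a_{1/\delta}u_rv\|\le\delta\text{ for some }0\ne v\in\Delta\}|
\ll\delta\,\alpha(\Delta)^{1/2},
$$
with an absolute implied constant.
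\end{lem}

\begin{proof}
Write $\alpha=\alpha(\Delta)$, and consider the primitive vectors $v$ that occur
for some $r$. They satisfy $\|v\|\ll1$ and $|Q_0(v)|\le\delta^2$. The condition
on $r$ implies $|v_1+rv_2+r^2v_3/2|\le\delta^2$, so each $v$ accounts for a set
of measure $O(\delta\|v\|^{-1/2})$.

If these vectors span $\R^3$, all successive minima of $\Delta$ are comparable
to one. There are then $O(1)$ vectors, each of norm $\gg1$, and we are done.

Otherwise they lie in a plane $V$ in which $\Delta\cap V$ is a lattice of
covolume at least $1/\alpha$. No plane is totally isotropic, so
$\|Q_0|_V\|\gg1$. By the sublevel estimate, the vectors with
$\rho/2<\|v\|\le\rho$ lie in $O(1)$ sectors of radius $\rho$ and angle
$\theta\le1$, with $\theta\ll\delta/\rho$. Consecutive primitive vectors in a
sector span nonoverlapping triangles of area at least $1/(2\alpha)$. Hence a
sector contains at most $1+\rho^2\theta\alpha$ of them. Summing over dyadic
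$\rho$ with $1/\alpha\le\rho\ll1$, the measure is
$$
\ll\delta\sum_\rho\rho^{-1/2}(1+\rho\delta\alpha)
\ll\delta\alpha^{1/2}+\delta^2\alpha .
$$
It is also at most one, and $\min(1,\delta^2\alpha)\le\delta\alpha^{1/2}$.
\end{proof}

From now on, given $T\ge1$ and $T^{-1}\le\delta\le1$, we put
\begin{equation}\label{eq:scales}
S=\delta T,\qquad\eps=\max(\delta,S^{-1}).
\end{equation}
Thus $\eps^{-1}\le S\le\eps T$. For $\mathcal B\subset I$, let
$\mathcal B^+\subset[-3,3]$ be its closed $1/S$-neighborhood.

\begin{lem}[Global estimate]\label{lem:global}
Fix a unimodular lattice $\Delta$. Suppose that $a_Tu_r\Delta$ has a nonzero
vector of norm at most $\delta$ for every $r\in\mathcal B\subset I$. Then
$|\mathcal B|\ll\delta|\mathcal B^+|^{1/3}$.
\end{lem}

\begin{proof}
Tile $\R$ by intervals $J=[r_0,r_0+1/S]$. We have
$a_Tu_{r_0+r/S}=a_{1/\delta}u_ra_Su_{r_0}$, and $\alpha(a_Su_r\Delta)$ changes by
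a bounded factor on $J$. Lemma~\ref{lem:local} therefore gives
$$
|\mathcal B\cap J|\ll\delta\int_J\alpha(a_Su_r\Delta)^{1/2}\,dr .
$$
The intervals meeting $\mathcal B$ lie in $\mathcal B^+$. Sum over them, and apply
H\"older's inequality and \eqref{eq:moment}.
\end{proof}

\section{Avoidance estimates}
Our next task is to bound the neighborhood $\mathcal B^+$. We use the following
case of \cite[Theorem~2.2]{Kl}.

\begin{theorem}[Quantitative nondivergence]\label{thm:qnd}
Let $\mathcal L$ be a lattice in a Euclidean space $E$, and let
$\Phi:\R\to\operatorname{GL}(E)$ be polynomial. There are $C>0$ and
$0<\tau\le1$, depending only on $\dim E$ and $\deg\Phi$, with the following
property. Let $0<\rho\le1$, and suppose that
$\sup_{|r|\le3}\|\Phi(r)\mathbf w\|\ge\rho^j$ for all $j\ge1$ and all
$0\ne\mathbf w\in\wedge^j\mathcal L$. Then, for every $\theta>0$,
$$
|\{|r|\le3:\|\Phi(r)e\|<\theta\text{ for some }0\ne e\in\mathcal L\}|
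\le C(\theta/\rho)^\tau .
$$
\end{theorem}

Let $V_k$ be the irreducible $H$-module of dimension $2k+1$. The eigenvalues of
$a_T$ on it are $T^i$, $|i|\le k$. The highest coordinate of $u_re$ is a
polynomial in $r$ whose coefficients are nonzero multiples of the coordinates
of $e$. Hence
\begin{equation}\label{eq:expand}
\sup_{|r|\le3}\|a_Su_re\|\gg S^k\|e\|\qquad(e\in V_k,\ S\ge1).
\end{equation}

Let $k\in\{1,2\}$ and $E=\R\oplus V_k$, with trivial action on $\R$. Choose an
inner product making $\R$ and the weight spaces of $V_k$ orthogonal. Write
$e=e_0+e_+$ and $p=p_0+p_+$ for the invariant and complementary parts of
$e\in E$ and $p\in E^*$. Fix a lattice $\mathcal L<E$, with dual lattice
$\mathcal L^*<E^*$.

\begin{prop}[Avoidance or approximation]\label{prop:avoid}
For each fixed $0<\gamma<1/2$ there is $0<c\le\gamma$ such that the following
holds, in the notation \eqref{eq:scales}. Let $\mathcal E$ be the set of $r\in I$
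for which some $e\in\mathcal L$ satisfies
\begin{equation}\label{eq:witness}
\|a_Tu_re\|\le\eps^{-c}\delta^k,\qquad\|e\|\ge\eps^cS^k .
\end{equation}
Then either $|\mathcal E^+|\ll\eps^c$, or there is $0\ne p\in\mathcal L^*$ with
\begin{equation}\label{eq:obstruction}
\|p_0\|+T^k\|p_+\|\le\eps^{-\gamma}.
\end{equation}
\end{prop}

\begin{proof}
We may assume that $\eps$ is small. Let $D$ act as the identity on $\R$ and as
multiplication by $\eps$ on $V_k$, and put $\Phi(r)=Da_Su_r$. Let $\tau$ be given
by Theorem~\ref{thm:qnd}, and set $\beta=\gamma/100$, $c=\tau\beta/2$ and
$\rho=\eps^{1-\beta}$.

If \eqref{eq:witness} holds, then
\begin{equation}\label{eq:e-bounds}
\|e_0\|\le\eps^{-c}\delta^k\le\eps^{1-c},\qquad\|e\|\ll\eps^{-c}S^k .
\end{equation}
For $|r'-r|\le1/S$ we also have
$\|a_Su_{r'}e\|\ll\delta^{-k}\|a_Tu_re\|\le\eps^{-c}$. So $\Phi(r')\mathcal L$ has
a nonzero vector of norm $O(\eps^{1-c})$ for every $r'\in\mathcal E^+$. If the
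hypothesis of Theorem~\ref{thm:qnd} holds, then
$|\mathcal E^+|\ll\eps^{\tau(\beta-c)}\le\eps^c$.

Suppose that it fails for $0\ne\mathbf w\in\wedge^j\mathcal L$, where $j\le6$.
Write $\mathbf w=\mathbf w'+\mathbf w''$ according to
$\wedge^jE=(\R\otimes\wedge^{j-1}V_k)\oplus\wedge^jV_k$. Undoing $D$ gives
$$
\sup_{|r|\le3}\|a_Su_r\mathbf w'\|\le\eps^{1-6\beta},\qquad
\sup_{|r|\le3}\|a_Su_r\mathbf w''\|\le\eps^{-6\beta}.
$$
For $j\ne2k+1$, the module $\wedge^jV_k$ has no nonzero invariant vector: it is
one of $0$, $V_1$, $V_2$ and $V_1\oplus V_3$. In that case \eqref{eq:expand} and
$S^{-1}\le\eps$ give $\|\mathbf w\|\ll\eps^{1-6\beta}$, contrary to discreteness.
Hence $j=2k+1=\dim E-1$. There is an $H$-isomorphism $\wedge^jE\simeq E^*$ taking
$\wedge^j\mathcal L$ to $\mathcal L^*$. It takes $\mathbf w''$ and $\mathbf w'$ to the
parts $p_0$ and $p_+$ of a nonzero $p\in\mathcal L^*$. By \eqref{eq:expand},
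\begin{equation}\label{eq:p-bounds}
\|p_0\|\ll\eps^{-6\beta},\qquad S^k\|p_+\|\ll\eps^{1-6\beta}.
\end{equation}

It remains to pass from scale $S$ to scale $T$. If \eqref{eq:obstruction} fails,
then $T^k\|p_+\|\gg\eps^{-\gamma}$. Let $r$ and $e$ satisfy \eqref{eq:witness}.
By \eqref{eq:e-bounds} and \eqref{eq:p-bounds}, the integer $p(e)$ is
$O(\eps^{1-6\beta-c})$, so it vanishes. Therefore
$$
|p_+(e)|=|p_0(e_0)|\ll\eps^{-6\beta-c}\delta^k .
$$
Let $e_-\in V_k$ be a unit vector of lowest weight. All other coordinates of
$u_re$ are at most $\eps^{-c}\delta^kT^{k-1}\le\eps^{1-c}S^k$. Hence
$$
e=t\bigl(u_{-r}e_-+O(\eps^{1-2c})\bigr),\qquad|t|\gg\eps^cS^k .
$$
It follows that
$$
|p_+(u_{-r}e_-)|\ll\eps^{-6\beta-2c}T^{-k}+\eps^{1-2c}\|p_+\|
\ll\eps^{\gamma/2}\|p_+\|.
$$
The polynomial $r\mapsto p_+(u_{-r}e_-)$ has degree at most four and norm
comparable to $\|p_+\|$. So $\mathcal E$ lies in $O(1)$ intervals of length
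$O(\eps^{\gamma/8})$, and $|\mathcal E^+|\ll\eps^{\gamma/8}+S^{-1}\ll\eps^c$.
\end{proof}

We apply the proposition to three lattices. In each case, for small $\eps$,
\eqref{eq:obstruction} produces a rational approximation.

(a) Let $E=\Sym^2\R^3$ and $k=2$, and let $\mathcal L$ be spanned by the tensors
$gv\otimes gv$, $v\in\Z^3$. Then $E^*$ is the space of quadratic forms, and its
invariant line is $\R Q_0$. Thus \eqref{eq:obstruction} gives a nonzero integral
form equal to $tQ+O(\eps^{-\gamma}T^{-2})$, where $|t|\ll\eps^{-\gamma}$ and
necessarily $|t|\gg1$. Rescaling it to determinant $-1$ gives a form $Q'$ with
\begin{equation}\label{eq:approxQ}
\hgt(Q')\ll\eps^{-2\gamma},\qquad T^2\|Q-Q'\|\ll\eps^{-\gamma}.
\end{equation}

(b) Replace $g$ by $g^\vee$ in (a). We obtain an approximation of $Q^{-1}$ of
height $O(\eps^{-\gamma})$. Its inverse again satisfies \eqref{eq:approxQ}.

(c) Let $E$ be the space of affine functions on $\R^3$, with $k=1$. Let
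$\mathcal L$ consist of those that are integral on $\iota(\Z^3)$. If
$e(\iota(x))=n_0+w\cdot x$, then $e_0=n_0-w\cdot\xi$ and
$e_+=B_0(g^\vee w,\cdot)$. An element of $\mathcal L^*$ has the form
$$
p(e)=qn_0+\mathbf p\cdot w=qe_0+(q\xi+\mathbf p)\cdot w,\qquad(q,\mathbf p)\in\Z^4.
$$
Thus \eqref{eq:obstruction} forces $q\ne0$, and $\xi'=-\mathbf p/q$ satisfies
\begin{equation}\label{eq:approxxi}
\den(\xi')+T\|\xi-\xi'\|\ll\eps^{-\gamma}.
\end{equation}

\section{Uniform integrability and modified Siegel transforms}
We show that removing $\mathcal X_T$ makes the number of points in a ball
uniformly integrable. Equidistribution can then be applied. Fix $R\ge1$, and put
$$
\mathcal V_T(r)=\{x\in\Z^3:\|a_Tu_r\iota(x)\|\le R\}\qquad(r\in I).
$$

\begin{lem}[Many points in a ball]\label{lem:crowd}
There is $C_R$ such that, if $0<\delta\le1$ and $\#\mathcal V_T(r)\ge C_R/\delta$,
then one of the following holds.
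\begin{enumerate}
\item[(i)] $\mathcal V_T(r)$ lies on a line whose primitive direction $v$
satisfies $\|a_Tu_rgv\|\le\delta$.
\item[(ii)] $\mathcal V_T(r)$ lies in a plane whose primitive normal $w$
satisfies $\|a_Tu_rg^\vee w\|\le\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that the set has $n$ points and affine dimension $j$. Its convex hull has
a triangulation into at least $n-j$ lattice simplices. The image of the hull lies
in a ball of radius $R$, so the corresponding rank-$j$ sublattice of
$a_Tu_rg\Z^3$ has covolume $O(R^j/(n-j))$. For large $C_R$ this excludes $j=3$
and gives (i) or (ii).
\end{proof}

For $x\in\mathcal V_T(r)$ we have $\|x+\xi\|\ll T$. In the two cases,
$H$-invariance of $B_0$ gives, respectively,
\begin{align}
\|v\|&\ll\delta T,&|Q(v)|&\le\delta^2,&|B(v,x+\xi)|&\le R\delta,\label{eq:case1}\\
\|w\|&\ll\delta T,&|Q^{-1}(w)|&\le\delta^2,&|w\cdot(x+\xi)|&\le R\delta.\label{eq:case2}
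\end{align}

\begin{prop}[Structure of the cusp contribution]\label{prop:structure}
For each fixed $0<\gamma\le1/10$ there is $0<c\le\gamma$ such that the following
holds, in the notation \eqref{eq:scales}. The set
$$
\mathcal B=\{r\in I:\#\mathcal V_T(r)\ge C_R/\delta\}
$$
has measure $O(\delta)$. For all $r\in\mathcal B$ outside a set of measure
$O(\delta\eps^c)$, there is a rational $P'$ with $Z_T(P')\le\eps^{-\gamma}$ such
that every point of $\mathcal V_T(r)$ lies on a null line $\ell$ of $P'$ with
$\eps^{-1/2}\le\|\ell\|\le\eps^{1/2}T$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:crowd}, and Lemma~\ref{lem:global} for the lattices $g\Z^3$ and
$g^\vee\Z^3$, every $\mathcal B'\subset\mathcal B$ satisfies
$|\mathcal B'|\ll\delta|(\mathcal B')^+|^{1/3}$. This proves the first assertion.
For the second, we may therefore assume that $\eps$ is small. We may also discard
any subset whose neighborhood has measure bounded by a positive power of $\eps$.

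Put $\gamma_1=\gamma/4$, and let $c_1$ be its exponent in
Proposition~\ref{prop:avoid} for $k=1$. Put $\gamma_2=c_1/4$, and let $c_2$ be its
exponent for $k=2$. To each $r\in\mathcal B$ attach its vector $v$ or $w$.

\smallskip\noindent\textbf{Step 1: vectors of small norm.}
Suppose that $\|v\|<\eps^{c_2/3}S$. The first two coordinates of $a_Su_rgv$ are at
most $\delta$, and the third is $O(\eps^{c_2/3})$. Hence
$\alpha(a_Su_{r'}g\Z^3)\gg\eps^{-c_2/3}$ for $|r'-r|\le1/S$. By \eqref{eq:moment}
we may discard such $r$. The same applies to $w$. So assume that the attached
vector has norm at least $\eps^{c_2/3}S$.

\smallskip\noindent\textbf{Step 2: the quadratic part.}
The tensor $gv\otimes gv$ or $g^\vee w\otimes g^\vee w$ satisfies
\eqref{eq:witness} with exponent $c_2$, for the lattice (a) or (b). Either all
remaining $r$ can be discarded, or there is $Q'$ satisfying \eqref{eq:approxQ}
with $\gamma_2$ in place of $\gamma$. Assume the latter.

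\smallskip\noindent\textbf{Step 3: the shift.}
In case (i), put $w=\mu Q'v\in\Z^3$. Then $\|w\|\gg\|v\|$ and
$g^\vee w=\mu gv+\mu g^\vee(Q'-Q)v$, so
$$
\|a_Tu_rg^\vee w\|\ll\mu\delta(1+T^2\|Q-Q'\|)\ll\eps^{-3\gamma_2}\delta .
$$
In case (ii) the given $w$ satisfies this bound as well. Choose
$x_0\in\mathcal V_T(r)$, and define the affine function $e$ by
$e(\iota(x))=w\cdot(x-x_0)$. Its constant part obeys
$|e_0|=|B_0(g^\vee w,\iota(x_0))|\le R\|a_Tu_rg^\vee w\|$. Thus $e$ satisfies
\eqref{eq:witness} with exponent $c_1$, for the lattice (c). Either all remaining
$r$ can be discarded, or there is $\xi'$ satisfying \eqref{eq:approxxi} with
$\gamma_1$. In the latter case $P'(x)=Q'(x+\xi')$ has
$Z':=Z_T(P')\ll\eps^{-3\gamma_1}$, so $Z'\le\eps^{-\gamma}$.

\smallskip\noindent\textbf{Step 4: integrality.}
Let $x\in\mathcal V_T(r)$. In case (i), \eqref{eq:case1} shows that $Q'(v)$ and
$B'(v,x+\xi')$ are $O(Z'\delta)$. Both lie in $(\mu\den(\xi'))^{-1}\Z$, and
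$\mu\den(\xi')\ll Z'$. So both vanish, and $x+\R v$ is a null line of $P'$.

In case (ii), \eqref{eq:case2} shows that $Q'^{-1}(w)\in\mu^{-2}\Z$ and
$w\cdot(x+\xi')\in\den(\xi')^{-1}\Z$ are $O(Z'\delta)$. Again both vanish. Let $v$
be the primitive vector proportional to $\mu^2Q'^{-1}w$. Then $x+\R v$ is a null
line of $P'$. Since $\mu Q'v$ is an integral multiple of $w$, we have
$\|w\|/Z'\ll\|v\|\ll Z'^2\|w\|$.

In both cases $\eps^{2\gamma}S\ll\|v\|\ll\eps^{-2\gamma}S$. The required range
follows from $\eps^{-1}\le S\le\eps T$.
\end{proof}

For $1\le T_1\le T$, put
$n_{T_1,T}(r)=\#(\mathcal V_{T_1}(r)\smallsetminus\mathcal X_T)$, and write
$n_T=n_{T,T}$.

\begin{cor}[Uniform integrability]\label{cor:ui}
For large $T$ and $1\le T_1\le T$,
\begin{equation}\label{eq:mean}
\int_In_{T_1,T}(r)\,dr\ll1+\log(T/T_1).
\end{equation}
Moreover,
\begin{equation}\label{eq:ui}
\lim_{M\to\infty}\limsup_{T\to\infty}\int_{\{n_T>M\}}n_T(r)\,dr=0 .
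\end{equation}
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:structure} at scale $T_1$, with $\gamma=\eta/2$. Here
$T_1^{-1}\le\delta\le1$ and $\eps=\max(\delta,(\delta T_1)^{-1})$. We claim that
\begin{equation}\label{eq:tail}
|\{r\in I:n_{T_1,T}(r)\ge C_R/\delta\}|\ll\delta\min\bigl(1,(T/T_1)^2\eps^c\bigr).
\end{equation}
If $(T/T_1)^2>\eps^{-\gamma}$, this is the first assertion of the proposition.
Otherwise the polynomial $P'$ in its second assertion satisfies
$$
Z_T(P')\le(T/T_1)^2Z_{T_1}(P')\le\eps^{-\eta}\le T^\eta .
$$
So $P'=P_T$ by Lemma~\ref{lem:unique}, and $Z_T(P_T)^A\le\eps^{-1/2}$. The lines
supplied by the proposition are then resonant at scale $T$, and
$n_{T_1,T}(r)=0$. This proves \eqref{eq:tail}.

The first bounds in \eqref{eq:case1} and \eqref{eq:case2} show that always
$\#\mathcal V_{T_1}(r)\ll T_1$. Summing \eqref{eq:tail} over dyadic $\delta$ now
gives \eqref{eq:mean}. It also gives
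$$
\int_{\{n_T>M\}}n_T\,dr\ll M^{-c}+\bigl(T^{-1}\sup_In_T\bigr)^c .
$$

It remains to prove that $\sup_In_T=o(T)$. Fix $\kappa>0$, suppose that
$\#\mathcal V_T(r)\ge\kappa T$, and take $\delta=C_R/(\kappa T)$ in
Lemma~\ref{lem:crowd}. The vector $v$ or $w$ lies in a finite set independent of
$T$. In case (ii), \eqref{eq:case2} forces $Q^{-1}(w)=w\cdot(x+\xi)=0$ for large
$T$. In case (i), \eqref{eq:case1} forces $Q(v)=0$, so $B(v,x+\xi)$ is constant
along the line. Also $\|v\wedge(x+\xi)\|\ll T\cdot R\delta\ll1$, which leaves
finitely many possible lines. Hence $B(v,x+\xi)=0$ for large $T$. In both cases
$\mathcal V_T(r)\subset\mathcal S$, so $n_T(r)=0$.
\end{proof}

Let $X$ be the space of affine unimodular lattices in $\R^3$, a homogeneous space
of $\SL_3(\R)\ltimes\R^3$, and let $\Omega=\iota(\Z^3)$. By Ratner's theorem
\cite{Ra}, $\overline{H\Omega}=L\Omega$ for a closed connected group $L\supset H$,
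and this orbit carries an $L$-invariant probability measure $m$. By Shah's theorem
\cite[Theorem~1.4]{Sh}, for bounded continuous $\phi$ on $I\times X$,
\begin{equation}\label{eq:shah}
\lim_{T\to\infty}\int_I\phi(r,a_Tu_r\Omega)\,dr=\int_I\int_X\phi\,dm\,dr .
\end{equation}
The following mean value formula is standard (compare \cite{MM}); we include the
short proof.

\begin{lem}[Mean value formula]\label{lem:siegel}
For $f\in C_c(\R^3\smallsetminus\{0\})$, one has
$$
\int_X\sum_{z\in\Omega'}f(z)\,dm(\Omega')=\int_{\R^3}f(z)\,dz .
$$
\end{lem}

\begin{proof}
Modulo the Lie algebra of $H$, that of $\SL_3(\R)\ltimes\R^3$ is $V_2\oplus V_1$.
So either $L$ contains all translations, or $L$ is $H$ or $\SL_3(\R)$. In the first
case, average over translations.

In the other cases the stabilizer of $\Omega$ is a lattice in $L$, hence Zariski
dense. Conjugated by $\iota$, it is a group of integral affine maps whose only
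fixed point is $-\xi$. So $\xi\in\Q^3$. If $L=H$, the forms invariant under its
linear parts are the multiples of $Q$, and $P$ would be rational. Thus
$L=\SL_3(\R)$.

By invariance the left side is then $c(\xi)\int f$. The constant depends only on the
order of $\xi$ in $\Q^3/\Z^3$, because $\SL_3(\Z)$ is transitive on the elements of
each order. Siegel's formula \cite{Si} for $q^{-1}\Z^3$ says that these constants
sum to $q^3$ over $q^{-1}\Z^3/\Z^3$. Induction on $q$ gives $c(\xi)=1$.
\end{proof}

\begin{prop}[Limit of the modified Siegel transform]\label{prop:limit}
Let $f\ge0$ be continuous with compact support in $I\times\{z:z_3\ne0\}$. Then
$$
\lim_{T\to\infty}\int_I\sum_{x\in\Z^3\smallsetminus\mathcal X_T}
f(r,a_Tu_r\iota(x))\,dr=\int_I\int_{\R^3}f(r,z)\,dz\,dr .
$$
\end{prop}

\begin{proof}
Let $f_T^\circ(r)$ be the sum, and let $f_T(r)$ be the same sum over all of $\Z^3$.
A nonzero term, with $y=\iota(x)$, has
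$$
|P(x)|\ll1,\qquad\|y\|\asymp|y_3|\asymp T,\qquad|r+y_2/y_3|\ll1/T .
$$
The points of $\mathcal S$ with $|P|\ll1$ lie within $O(1)$ of finitely many lines
through the origin. They therefore contribute only on a set of $r$ of measure
$O(1/T)$. By \eqref{eq:few}, with $Z=Z_T(P_T)$, each resonant line contributes on a
set of measure $O(Z/T)$, and all of them on a set of measure $O(1/Z)$. Hence
$f_T^\circ=f_T$ outside a set of measure $o(1)$.

For fixed $M$, \eqref{eq:shah} now gives
$$
\int_I\min(f_T^\circ,M)\,dr\longrightarrow
\int_I\int_X\min\Big(\sum_{z\in\Omega'}f(r,z),M\Big)\,dm(\Omega')\,dr .
$$
For suitable $R$ we have $f_T^\circ\ll n_T$. Let $M\to\infty$, using \eqref{eq:ui}
on the left, and monotone convergence and Lemma~\ref{lem:siegel} on the right.
\end{proof}

\section{Counting and completion}
We convert the preceding limit into a count, by the usual method of
\cite[Section~3]{EMM98}. We use two choices of $g$: the given one, and its
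composition with $(z_1,z_2,z_3)\mapsto(z_3,-z_2,z_1)$. The set $\mathcal X_T$ does
not depend on this choice.

\subsection{The remaining points}

\begin{prop}[The volume term]\label{prop:count}
For every $a<b$,
$$
\#\{x\in\Z^3\smallsetminus\mathcal X_T:\|x\|<T,\ a<P(x)<b\}=C_Q(b-a)T+o(T).
$$
\end{prop}

\begin{proof}
Fix $b_1>0$. Suppose that $T_1\le\|x\|<2T_1$ and $|P(x)|\le b_1$, with $T_1\le T$
large. For one choice of $g$, the vector $y=\iota(x)$ has $|y_3|\ge|y_1|$. Then
$|y_3|\asymp T_1$ and $|y_2/y_3|<3/2$. If $|r+y_2/y_3|\le1/T_1$, the vector
$z=a_{T_1}u_ry$ has $|z_2|\ll1$, $|z_3|\asymp1$ and $|Q_0(z)|\le b_1$. So
$x\in\mathcal V_{T_1}(r)$ for a fixed $R$. By \eqref{eq:mean}, there are
$O(T_1(1+\log(T/T_1)))$ such $x$ outside $\mathcal X_T$. Summing over dyadic $T_1$
gives, for $0<\theta\le2$,
\begin{equation}\label{eq:shell}
\#\{x\in\Z^3\smallsetminus\mathcal X_T:\|x\|<\theta T,\ |P(x)|\le b_1\}
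\ll1+\theta^{1/2}T .
\end{equation}

Let $\psi\in C_c(\R)$ and $\chi\in C_c(\{0<\|x\|<2\})$ be nonnegative. We claim that
\begin{equation}\label{eq:smooth}
\sum_{x\in\Z^3\smallsetminus\mathcal X_T}\psi(P(x))\chi(x/T)
=\int_{\R^3}\psi(P(x))\chi(x/T)\,dx+o(T).
\end{equation}
If $\chi$ is supported in $\{Q\ne0\}$, the sum and the integral vanish for large
$T$. By a partition of unity, we may therefore assume that $\chi$ is supported in
$\{|(gx)_2|<2|(gx)_3|\}$ for one choice of $g$. Take $0\le\vartheta\in C_c(\R)$ with
integral one, and put
$$
f(r,z)=|z_3|\,\vartheta(z_2)\,\psi(Q_0(z))\,
\chi\bigl(g^{-1}u_{-r}(0,0,z_3)^{\intercal}\bigr).
$$
This function has compact support in $I\times\{z_3\ne0\}$. If $y=\iota(x)$ and
$z=a_Tu_ry$, then $z_2=y_2+ry_3$ and $z_3=y_3/T$. When $r$ and $z$ are bounded, the
argument of $\chi$ is $x/T+O(1/T)$. Changing variables from $r$ to $z_2$, we obtain
$$
T\int_If(r,a_Tu_r\iota(x))\,dr=\psi(P(x))\bigl(\chi(x/T)+o(1)\bigr).
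$$
The error is uniform in $x\in\R^3$, and for large $T$ it vanishes unless $\|x\|<2T$.

Sum this identity over $\Z^3\smallsetminus\mathcal X_T$. By
Proposition~\ref{prop:limit} and \eqref{eq:shell}, the sum in \eqref{eq:smooth} is
$T\iint f+o(T)$. Integrating the identity over $\R^3$ gives the same value for the
integral. This proves \eqref{eq:smooth}.

By the coarea formula, that integral is $T\int\psi\int\chi\,d\lambda_Q+o(T)$.
Approximate the indicators of $(a,b)$ and $\{\theta\le\|x\|<1\}$ from above and
below. Then let $\theta\to0$, using \eqref{eq:shell}.
\end{proof}

\subsection{Completion of the proofs}
Theorem~\ref{thm:main} is the sum of Propositions~\ref{prop:omitted}
and~\ref{prop:count}.

For the other statements, put $d_T=\dist(P,P_T)$. We have $W_T(P_T)\ge Td_T$ and
$\log T\le\log(1/d_T)+\log(1+Td_T)$. Hence \eqref{eq:size} gives
\begin{equation}\label{eq:final}
\cres(a,b;T)\log T\ll\varrho(P_T)\log(1/d_T).
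\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:dio}]
By Lemma~\ref{lem:decay}, the right side of \eqref{eq:final} is
$O(\hgt(P_T)^{1/50-1/43})$, which tends to zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
We have $0\le\cres\ll Z_T(P_T)^{-1/43}\to0$. So it suffices to find arbitrarily
large $T$ with $Z_T(P_T)>T^\eta$. Suppose there are none. For large $T$ and
$T\le T_2\le2T$, we then have $Z_{T_2}(P_T)\le4T^\eta$, so $P_{T_2}=P_T$ by
Lemma~\ref{lem:unique}. Thus $P_T$ is eventually constant, which contradicts
$\hgt(P_T)\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Assume the condition, and write $P'=P_T$. If $\xi=0\ne\xi'$, or if $Q$ is a multiple
of a rational form and $Q'\ne Q$, then $d_T\gg1/\hgt(P_T)$. Along such $T$, the right
side of \eqref{eq:final} tends to zero by Lemma~\ref{lem:decay}. Along the other $T$
it tends to zero by assumption. So \eqref{eq:expected} holds.

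Conversely, let $P'\to P$ along a sequence of the stated kind for which
$\varrho(P')\log(1/d)\gg1$, where $d=\dist(P,P')$. Lemma~\ref{lem:decay} gives
$\hgt(P')\ll(\log(1/d))^{43}$. Take $T=d^{-1/3}$. Then $W_T(P')\to0$ and
$Z_T(P')\ll(\log T)^{43}$, so $P'=P_T$. By \eqref{eq:F}, $\Psi_\omega(t)\to0$
uniformly for $|t|<1$. Now \eqref{eq:cres} and \eqref{eq:sigma-lower} give
$$
\cres(-1,b_0+1;T)\log T\ge2\sigma_{P'}([0,b_0])\log T\gg1 .
$$
By Theorem~\ref{thm:main}, \eqref{eq:expected} fails for the interval $(-1,b_0+1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cf}]
Apply Theorem~\ref{thm:sharp} with $Q'=Q$. Unless $\xi'=(0,p_j/q_j,0)$ for a
convergent $p_j/q_j$ of $\beta$, Legendre's theorem gives
$\dist(P,P')\gg\den(\xi')^{-2}$. Such $P'$ satisfy the condition by
Lemma~\ref{lem:decay}. For a convergent, $\log(1/\dist(P,P'))\asymp\log q_{j+1}$.

The null direction $(s^2,st,t^2)$, with $s,t$ coprime, has tangent plane with
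primitive normal $(t^2,-2st,s^2)$. This plane is integral exactly when
$q_j\mid2st$. Among the $p^{i-1}(p+1)$ points of $\mathbb P^1(\Z/p^i\Z)$, exactly two
have $st=0$. Coprime pairs are equidistributed in the projective line modulo any
fixed integer, so
$$
\varrho(P')\asymp\frac1{q_j}\prod_{p\mid q_j}\frac{2p}{p+1},
$$
the prime $2$ affecting only the implied constants. This gives the stated criterion.
\end{proof}

\end{document}
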